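# Self-absorbing simple nuclear C\*-algebras are 𝒵-stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Winter proved that strongly self-absorbing C\*-algebras absorb the Jiang–Su algebra $\mathcal Z$. We remove the word "strongly": every simple, separable, unital, nuclear C\*-algebra $D\ne\mathbb C$ with $D\cong D\otimes D$ is $\mathcal Z$-stable. We also show that a tensor product of three infinite-dimensional, simple, separable, unital, nuclear C\*-algebras is $\mathcal Z$-stable as soon as two of them contain $\mathcal Z$ unitally. The main step produces uniform property Γ in a tensor product without any central sequence hypothesis on the factors.

## 1. Introduction

Let $\mathcal S$ be the class of simple, separable, unital, nuclear, infinite-dimensional C\*-algebras.

### Previous results

Winter [25] proved that every strongly self-absorbing C\*-algebra $D$ is $\mathcal Z$-stable. Such an algebra belongs to $\mathcal S$ and satisfies $D\cong D\otimes D\cong D^{\otimes\infty}$ [23].

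Dadarlat and Toms [4] proved that $A^{\otimes\infty}$ is $\mathcal Z$-stable if it unitally contains a subhomogeneous algebra without characters. The strongest result in this direction is due to OpenAI [13] and answers questions from [4, 11]. It states that a separable unital C\*-algebra is $\mathcal Z$-stable if and only if its central sequence algebra has no characters. In particular, $A^{\otimes\infty}$ is $\mathcal Z$-stable whenever $A$ is separable, unital and has no characters.

All these theorems start from a supply of central sequences. A bare isomorphism $D\cong D\otimes D$ does not give approximately central copies of $D$; see Section 7.

For finite tensor products, $\mathcal Z$-stability is known for special models, such as AH algebras with controlled dimension growth [21] and crossed products by minimal homeomorphisms [5]. The Toms–Winter conjecture, now proved (see [7, 14]), reduces $\mathcal Z$-stability in $\mathcal S$ to strict comparison, which still has to be verified.

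Uniform property Γ can fail in $\mathcal S$ [22]. Recent sufficient conditions are subquadratic AH dimension growth [9], stable rank one with tracially locally finite nuclear dimension [24], and real rank zero of the uniform tracial ultrapower [14].

### New results

"Order zero" always means completely positive, contractive and order zero. We use two conditions on the unit of a C\*-algebra $A$. Neither involves centrality.

* **(TD)** For every $k$ and $\varepsilon>0$ there is an order zero map $\varphi:M_k\to A$ with $\tau(1-\varphi(1))<\varepsilon$ for all tracial states $\tau$.
* **(BD)** There is $K\in\mathbb N$ such that for every $k$ there is an order zero map $\varphi:M_k\to A$ with $[1]\le K[\varphi(1)]$ in the Cuntz semigroup.

Both pass along unital \*-homomorphisms. Both hold if $A$ unitally contains $\mathcal Z$ or a UHF algebra. In particular, they hold if $A\in\mathcal S$ has real rank zero [6]. In $\mathcal S$, condition (TD) also follows from uniform property Γ, and hence from having finitely many extremal traces [2].

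**Theorem A.**

1. *Every simple, separable, unital, nuclear C\*-algebra $D\neq\mathbb C$ with $D\cong D\otimes D$ is $\mathcal Z$-stable.*
2. *If $A,B\in\mathcal S$, $A\cong A\otimes B$, and $B$ satisfies (TD), then $A$ is $\mathcal Z$-stable.*

**Theorem B.** *Let $A_1,A_2,A_3\in\mathcal S$, and suppose that $A_1$ satisfies (BD).*

1. *If $A_2$ has uniform property Γ, then $A_1\otimes A_2$ is $\mathcal Z$-stable.*
2. *If $A_2$ satisfies (TD), then $A_1\otimes A_2\otimes A_3$ is $\mathcal Z$-stable.*

*In particular, $A^{\otimes3}$ is $\mathcal Z$-stable whenever $A\in\mathcal S$ contains $\mathcal Z$ unitally.*

**Theorem C.** *Let $A,B$ be separable, unital, nuclear C\*-algebras admitting tracial states. If $A$ satisfies (TD) and $B$ has no nonzero finite-dimensional representations, then $A\otimes B$ has uniform property Γ.*

Theorem A(1) contains Winter's theorem and assumes nothing about the isomorphism, the flip, the traces or the UCT. Theorem B replaces an infinite tensor product by three factors, which may be different. The proofs use none of the 2026 results cited above.

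## 2. Notation and quoted results

We write $T(A)$ for the tracial states and $\|x\|_{p,\tau}=\tau(|x|^p)^{1/p}$. For $a\ge0$, let $d_\tau(a)=\lim_n\tau(a^{1/n})$, and let $[a]$ be the Cuntz class of $a$. The product $[a]\otimes[b]=[a\otimes b]$ is additive and monotone in each variable.

Fix a free ultrafilter $\omega$. Then $A_\omega$ is the norm ultrapower, $A^\omega$ is the uniform tracial ultrapower, and $T_\omega(A)$ is the set of limit traces. We use the structure theory and functional calculus of order zero maps [26], and the following results.

**(F1)** If $P,Q\in\mathcal S$ and one of them has no tracial state, then $P\otimes Q$ is purely infinite. Hence it is $\mathcal O_\infty$-stable and $\mathcal Z$-stable. This is due to Kirchberg [18, Theorems 4.1.10 and 7.2.6], given that stably finite unital nuclear algebras have traces.

**(F2)** Let $P\in\mathcal S$ have traces, and let $a,b\in M_\infty(P)_+$ satisfy $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(P)$. For each $\varepsilon>0$ there is $k\ge1$ with $k[(a-\varepsilon)_+]\le k[b]$. This follows from strict comparison of $P\otimes M_{2^\infty}$ [17] and Haagerup's theorem that quasitraces on exact algebras are traces.

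**(F3)** A separable unital algebra $C$ with traces has uniform property Γ if and only if some projection $p\in C^\omega\cap C'$ satisfies $\tau(pc)=\tau(c)/2$ for all $c\in C$ and $\tau\in T_\omega(C)$. If this holds and $C\in\mathcal S$, then every $M_k$ embeds unitally in $C^\omega\cap C'$. Such an embedding lifts to an order zero map into $C_\omega\cap C'$, and further to a sequence of order zero maps into $C$. See [2, Section 1, Proposition 2.3 and Theorem 4.6].

**(F4)** Let $C$ be separable and unital. Suppose an order zero map $\psi:M_2\to C_\omega\cap C'$ satisfies $1-\psi(1)\precsim(\psi(e_{11})-\frac12)_+$ in $C_\omega\cap C'$. Then $Z_{2,3}$ maps unitally to $C_\omega\cap C'$ [19, Proposition 5.1], so $C$ is $\mathcal Z$-stable ([4]; see [11, Theorem 2.5]).

**(F5)** For nonzero $y\in(P\otimes Q)_+$ there is $x\ne0$ such that $xx^*$ lies in the hereditary subalgebra generated by $y$ and $x^*x=y_1\otimes y_2$, with $y_1,y_2\ge0$. This is Kirchberg's slice lemma [18, Lemma 4.1.9].

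**(F6)** An injective type II₁ von Neumann algebra $M$ with separable predual is isomorphic to $Z(M)\,\bar\otimes\,\mathcal R$, where $\mathcal R$ is the hyperfinite II₁ factor (Connes; see [20, Chapter XVI]).

## 3. Dividing the unit in tensor powers

The following lemma can also be deduced from [13]. We give a short direct proof, whose first step is Winter's method of joining order zero maps [25, Section 2].

**Lemma 1.** *Let $B\in\mathcal S$, $k\ge2$ and $\varepsilon>0$. For large $N$ there is an order zero map $\Phi:M_k\to B^{\otimes N}$ with $[1]\le2[\Phi(1)]$ and $\tau(1-\Phi(1))<\varepsilon$ for all $\tau\in T(B^{\otimes N})$.*

*Proof.* Order zero maps $\varphi_i:M_k\to B_i$ into unital algebras, $i=1,2$, induce unital \*-homomorphisms from $E=\{g\in C([0,1],M_k):g(0)\in\mathbb C1\}$. Choose a path $(u_r)_{r\in[0,1]}$ of unitaries in $M_k\otimes M_k$ from $1$ to the flip. The formula
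$$\chi(x)(s,t)=(s+t-st)\,u_{t/(s+t)}(x\otimes1)u_{t/(s+t)}^*,$$
with value $0$ at the origin, defines an order zero map into $E\otimes E$. Its image in $B_1\otimes B_2$ satisfies
$$1-\chi(1)=(1-\varphi_1(1))\otimes(1-\varphi_2(1)).$$

Glimm's halving lemma and functional calculus give an order zero map $\varphi:M_k\to B$ and a nonzero $h\ge0$ with $\varphi(1)h=h$. Put $f=1-\varphi(1)$, so that $fh=0$. Iterating the construction above gives $\Phi$ with $1-\Phi(1)=f^{\otimes N}$.

If $B$ has traces, they are faithful, so $\rho=\max_{\tau\in T(B)}\tau(f)<1$. Every trace on $B^{\otimes N}$ satisfies $\tau(f\otimes y)\le\rho\,\tau(1\otimes y)$ for $y\ge0$. Therefore $\tau(f^{\otimes N})\le\rho^N$.

By simplicity, write $1=e_1+\dots+e_d$ with $d\ge2$ and $0\le e_a\precsim h$. For each pair $i<j\le N$, choose $(a_{ij},b_{ij})\in\{1,\dots,d\}^2$ independently and uniformly. The probability that some $\sigma\in\{1,\dots,d\}^N$ has $(\sigma_i,\sigma_j)\ne(a_{ij},b_{ij})$ for all $i<j$ is at most
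$$d^N(1-d^{-2})^{N(N-1)/2}.$$
For large $N$ this is less than $1$, so we can fix a choice admitting no such $\sigma$. With superscripts indicating tensor positions,
$$1=\sum_\sigma e_{\sigma_1}\otimes\dots\otimes e_{\sigma_N}\le\sum_{i<j}e_{a_{ij}}^{(i)}e_{b_{ij}}^{(j)}.$$

Multiplying on both sides by $(f^{\otimes N})^{1/2}$ gives $[f^{\otimes N}]\le\sum_{i<j}[h_{ij}]$, where $h_{ij}$ has $h$ in positions $i,j$ and $f$ elsewhere. The $h_{ij}$ are mutually orthogonal and orthogonal to $f^{\otimes N}$. Thus $\sum[h_{ij}]\le[\Phi(1)]$, and
$$[1]\le[f^{\otimes N}]+[\Phi(1)]\le2[\Phi(1)].\qquad∎$$

## 4. Simulating independent random elements

In Sections 4 and 5, $A$ and $B$ are as in Theorem C, and $C=A\otimes B$. We construct fixed elements of $C$ that have, in every trace at once, approximately the second moments of independent copies of one random element.

The first lemma is a Gaussian expander estimate of the kind developed by Haagerup–Thorbjørnsen [8] and Pisier [15]. Write $\mathrm{tr}$ and $\mathrm{Tr}$ for the normalized and unnormalized traces, and put
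$$\Pi=\int_{U(n)}u^*\otimes u\,du=\frac1n\sum_{p,q}e_{pq}\otimes e_{qp}\in M_n\otimes M_n^{\rm op}.$$

**Lemma 2.** *There is an absolute constant $\kappa$ such that for every $J$ there are $n$ and self-adjoint $G_1,\dots,G_J\in M_n$ with the following properties.*

1. *$\big\|\sum\Lambda_{\alpha\beta}G_\alpha\otimes G_\beta-\mathrm{Tr}(\Lambda)\Pi\big\|\le\kappa\|\Lambda\|_{\rm HS}$ in $M_n\otimes M_n^{\rm op}$, for all $\Lambda\in M_J$.*
2. *$\|\sum\lambda_\alpha G_\alpha\|_{2,\rm tr}\le2\|\lambda\|_2$ for all $\lambda\in\mathbb C^J$.*
3. *$\sum_{\alpha,\beta,\gamma,\delta\in I}|\mathrm{tr}(G_\alpha G_\beta G_\gamma G_\delta)|\le3|I|^2$ for all $I\subset\{1,\dots,J\}$.*

*Proof.* Take independent GUE matrices with $\mathbb E\,\mathrm{tr}(G_\alpha^2)=1$. Then $\mathbb E(G_\alpha\otimes G_\beta)=\delta_{\alpha\beta}\Pi$. As $n\to\infty$, their mixed moments converge in probability to those of free semicircular elements. For these, the sum in (3) is $2|I|^2$. So (2) and (3) hold with probability tending to one.

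Fix a real $\Lambda$ with $\|\Lambda\|_{\rm HS}=1$, and put $H(X,Y)=\sum\Lambda_{\alpha\beta}X_\alpha\otimes Y_\beta$. Let $G'$ be an independent copy of $G$. Then $X=(G+G')/\sqrt2$ and $Y=(G-G')/\sqrt2$ are independent GUE families, and
$$H(G,G)-H(G',G')=H(X,Y)+H(Y,X).$$
By orthogonal invariance, each term on the right is distributed as $S=\sum\lambda_\alpha X_\alpha\otimes Y_\alpha$, where the $\lambda_\alpha$ are the singular values of $\Lambda$. Jensen's inequality gives
$$\mathbb E\|H(G,G)-\mathrm{Tr}(\Lambda)\Pi\|^{2n}\le2^{2n}\,\mathbb E\|S\|^{2n}.$$

By Wick's formula, $\mathbb E\,\mathrm{tr}(X_{\alpha_1}\cdots X_{\alpha_{2n}})$ is a sum of weights $w(\pi)\ge0$ over the pairings $\pi$ that match equal indices. The same formula holds in the opposite algebra. The standard norm bound for GUE matrices gives an absolute constant $c$ with
$$\sum_\pi w(\pi)=\mathbb E\,\mathrm{tr}(X_1^{2n})\le c^{2n}.$$
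Every block $V$ of the join of two pairings has $|V|\ge2$, and $\sum\lambda_\alpha^2=1$. Since $S$ is self-adjoint,
$$\mathbb E\|S\|^{2n}\le n^2\sum_{\pi,\sigma}w(\pi)w(\sigma)\prod_{V\in\pi\vee\sigma}\sum_\alpha\lambda_\alpha^{|V|}\le n^2c^{4n}\le(2c^2)^{2n}.$$

Hence $\|H(G,G)-\mathrm{Tr}(\Lambda)\Pi\|\le8c^2$ outside an event of probability at most $4^{-n}$. Apply this to a finite $\frac12$-net of the unit sphere of $M_J(\mathbb R)$, and then split complex matrices into real and imaginary parts. This gives (1) with $\kappa=32c^2$, with probability tending to one. ∎

**Lemma 3.** *For $\eta>0$ there is a list of unitaries $b_1,\dots,b_N\in B$, invariant with multiplicities under $b\mapsto b^*$ and $b\mapsto ib$, such that*
$$N^{-2}\sum_{\alpha,\beta}|\tau(b_\alpha^*b_\beta)|^2\le\eta^2\qquad(\tau\in T(B)).$$

*Proof.* Let $\nu$ be a symmetric probability measure with full support on a countable dense subgroup of $U(B)$, with $\nu(1)\ge\frac12$. Fix $\tau\in T(B)$. On the Hilbert–Schmidt operators on $L^2(B,\tau)$, the map $R(x)=\sum_u\nu(u)uxu^*$ is a positive Hilbert space contraction.

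By strict convexity, a fixed vector of $R$ commutes with the left action of $B$. A nonzero one would give a finite-dimensional subrepresentation. Thus $R^r\to0$ strongly.

Let $p$ be the projection onto $\mathbb C1\subset L^2(B,\tau)$. Then
$$\|R^rp\|_{\rm HS}^2=\sum_{b,b'}\nu^{*r}(b)\nu^{*r}(b')|\tau(b^*b')|^2$$
is continuous in $\tau$ and decreases to zero. By Dini's theorem, the convergence is uniform on $T(B)$.

For large $r$, approximate $\nu^{*r}$ in $\ell^1$ by a symmetric, finitely supported probability measure with rational weights. Finally, replace each $b$ by the four elements $\pm b,\pm ib$. ∎

**Lemma 4.** *Let $m\in\mathbb N$, $\delta>0$, and let $\mathcal G\subset C$ be compact. There are $W_1,\dots,W_m\in C$ and a random contraction $w\in C$, with compactly supported distribution, such that for all $\tau\in T(C)$, $j,l\le m$ and $c,d\in\mathcal G$:*

1. *$\|W_j\|_{4,\tau}\le2$, and $\|1-w^*w\|_{2,\tau}\le\delta$ for every value of $w$;*
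2. *$|\tau(W_jc)|\le\delta$ and $|\tau(W_jcW_ld)|\le\delta$;*
3. *$|\tau(W_j^*cW_ld)-\delta_{jl}\,\mathbb E\,\tau(w^*cwd)|\le\delta$.*

*Proof.* Let $\eta>0$ be small, and take $b_1,\dots,b_N$ from Lemma 3. Apply Lemma 2 with $J=mN$, indexing the matrices as $G_{j\alpha}\in M_n$. By (TD), choose an order zero map $\varphi:M_n\to A$ such that $h=\varphi(1)$ satisfies $\tau(1-h)\le\delta^2/2$ on $T(A)$. Put
$$W_j=N^{-1/2}\sum_\alpha\varphi(G_{j\alpha})\otimes b_\alpha,\qquad w=\varphi(u)\otimes b,$$
where $u\in U(n)$ is Haar distributed and $b$ is chosen independently and uniformly from the list.

By convexity and continuity it suffices to consider extremal traces. These have the form $\tau=\tau_1\otimes\tau_2$.

We have $w^*w=h^2\otimes1$, and $(1-h^2)^2\le2(1-h)$. Also,
$$\tau_1(\varphi(x_1)\cdots\varphi(x_4))=\tau_1(h^4)\,\mathrm{tr}(x_1\cdots x_4),$$
so Lemma 2(3) gives $\tau(|W_j|^4)\le3$. This proves (1).

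These bounds do not depend on $\eta$. By linearity and approximation, it therefore suffices to show that the errors in (2) and (3) tend to zero with $\eta$ when $c=c_1\otimes c_2$ and $d=d_1\otimes d_2$ are tensors of contractions.

Let $\Omega$ be the average of the rank-one projections onto the vectors $b_\alpha\in L^2(B,\tau_2)$. Lemma 3 says that $\|\Omega\|_{\rm HS}\le\eta$. Thus $N^{-1}\sum_\alpha|\tau_2(b_\alpha c_2)|^2\le\eta$. Since $\varphi$ contracts the tracial $2$-norm, Lemma 2(2) gives $\sum_\alpha|\tau_1(\varphi(G_{j\alpha})c_1)|^2\le4$. By Cauchy–Schwarz,
$$|\tau(W_jc)|\le2\sqrt\eta.$$

Define a functional on $M_n\otimes M_n^{\rm op}$ by $\ell(x\otimes y)=\tau_1(\varphi(x)c_1\varphi(y)d_1)$. It has norm at most one, because left and right multiplication through $\varphi$ are commuting completely positive contractions into the operators on $L^2(A,\tau_1)$.

Put $L_{\alpha\beta}=N^{-1}\tau_2(b_\alpha^*c_2b_\beta d_2)$. If $X$ is the contraction $y\mapsto c_2yd_2$ on $L^2(B,\tau_2)$, then
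$$\|L\|_{\rm HS}^2=\mathrm{Tr}(\Omega X\Omega X^*)\le\eta^2.$$
Moreover,
$$\tau(W_j^*cW_ld)=\ell\Big(\sum_{\alpha,\beta}L_{\alpha\beta}G_{j\alpha}\otimes G_{l\beta}\Big).$$
By Lemma 2(1), this is within $\kappa\eta$ of $\delta_{jl}\mathrm{Tr}(L)\ell(\Pi)=\delta_{jl}\mathbb E\,\tau(w^*cwd)$.

For $\tau(W_jcW_ld)$, use instead $L'_{\alpha\beta}=N^{-1}\tau_2(b_\alpha c_2b_\beta d_2)$. Invariance under adjoints gives $\|L'\|_{\rm HS}=\|L\|_{\rm HS}$. Invariance under multiplication by $i$ gives $\mathrm{Tr}(L')=0$. Hence $|\tau(W_jcW_ld)|\le\kappa\eta$. ∎

## 5. Uniform property Γ

**Proposition 5.** *Let $F\subset C$ be a finite set of self-adjoint contractions and let $0<\varepsilon<1/12$. There is $s=s^*\in C$ such that, for all $\tau\in T(C)$ and $c\in F$,*
$$|\tau(sc)|\le\varepsilon,\quad|\tau((s^2-1)c)|\le3\varepsilon+2\sqrt\varepsilon,\quad\|[s,c]\|_{2,\tau}^2\le6\varepsilon,\quad\tau(s^4)\le17^2.$$

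*Proof.* **Step 1: one trace at a time.** Fix a countable dense subset of the unit ball of $C$. A *frame* of size $k$ is an array $\xi=(a_{pq})_{p,q\le k}$ from this subset. For $j=(q,r)\in\{1,\dots,k\}^2$, put
$$\Theta_j(x)=k^{-1/2}\sum_pa_{pq}\,x\,a_{rp}.$$
Define
$$\begin{aligned}\Delta_{\xi,\tau}(x)={}&\Big\|\sum_j\Theta_j(x)^*\Theta_j(x)-1\Big\|_{2,\tau}^2+\Big\|\sum_j\Theta_j(x)\Theta_j(x)^*-1\Big\|_{2,\tau}^2\\&+\sum_{c\in F}\sum_j\|[\Theta_j(x),c]\|_{2,\tau}^2.\end{aligned}$$
We claim that for each $\tau$ there is a frame $\xi$ with
$$\Delta_{\xi,\tau}(x)\le\varepsilon+2\|1-x^*x\|_{2,\tau}^2\quad\text{for every contraction }x\in C.\tag{5.1}$$

The algebra $M=\pi_\tau(C)''$ is injective. It is of type II₁ because $C$ has no nonzero finite-dimensional representations. By (F6), there is a unital copy of $M_k$ in $M$ such that each $c\in F$ is as close as we wish in $2$-norm to some $c'\in Z(M)\otimes M_k$.

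First use its matrix units $e_{pq}$ in place of the $a_{pq}$. Then each $\Theta_j(x)$ commutes with $Z(M)\otimes M_k$, and direct multiplication gives
$$\sum_j\Theta_j(x)^*\Theta_j(x)=E(x^*x),\qquad\sum_j\Theta_j(x)\Theta_j(x)^*=E(xx^*).$$
Here $E(y)=k^{-1}\sum_{p,r}e_{pr}ye_{rp}$ is the trace-preserving expectation onto $M\cap M_k'$.

Thus each of the first two terms of $\Delta$ is at most $\|1-x^*x\|_{2,\tau}^2$. Both displayed sums are at most $1$, so the last term is at most $4\sum_c\|c-c'\|_{2,\tau}^2$.

By Kaplansky's theorem, approximate the matrix units in $2$-norm by a frame. All expressions involved are fixed polynomials in contractions, so the error is uniform in $x$. This proves (5.1).

**Step 2: an almost orthogonal sequence.** List all frames as $\xi_1,\xi_2,\dots$, with each frame of size $k$ occupying a block of $64k^{10}$ consecutive places. Put $\delta_i=2^{-i}\varepsilon$.

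Suppose that self-adjoint $s_1,\dots,s_{i-1}$ have been chosen. Let $Z_i$ be the compact set of all elements
$$c,\quad Sc,\quad cS,\quad S^2,\quad S^3,\quad[c,[c,S]],$$
where $c\in F$ and $S=\sum_{r<i}\lambda_rs_r$ with $\lambda_r\in[0,1]$.

Let $k$ and $\Theta_j$ belong to $\xi_i$. Apply Lemma 4 with $m=k^2$ to obtain elements $W_j$ and a random contraction $w_i$. Put
$$y=\sum_j\Theta_j(W_j),\qquad s_i=\frac{y+y^*}{\sqrt2},$$
$$q_i=\frac12\,\mathbb E\sum_j\big(\Theta_j(w_i)^*\Theta_j(w_i)+\Theta_j(w_i)\Theta_j(w_i)^*\big).$$
Define a continuous affine function on $T(C)$ by
$$f_i(\tau)=\|q_i-1\|_{2,\tau}^2+\sum_{c\in F}\|[s_i,c]\|_{2,\tau}^2.$$
With suitable $\mathcal G$ and $\delta$ in Lemma 4, we obtain, for every $\tau$,
$$|\tau(s_iz)|\le\delta_i,\qquad|\tau((s_i^2-q_i)z)|\le\delta_i\qquad(z\in Z_i),\tag{5.2}$$
$$f_i(\tau)\le2\,\mathbb E\,\Delta_{\xi_i,\tau}(w_i)+\varepsilon/2,\qquad\|1-w_i^*w_i\|_{2,\tau}^2\le\varepsilon/8.\tag{5.3}$$

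Indeed, $\tau(s_iz)$, $\tau(s_i^2z)$ and $\|[y,c]\|_{2,\tau}^2$ expand into a fixed finite number of the terms estimated in Lemma 4 and their complex conjugates. The coefficients range over a compact set determined by $\xi_i$ and $Z_i$. This gives (5.2), and it makes $\|[y,c]\|_{2,\tau}^2$ uniformly close to $\mathbb E\sum_j\|[\Theta_j(w_i),c]\|_{2,\tau}^2$. Now (5.3) follows from convexity of $\|\cdot\|_{2,\tau}^2$ and the inequality $\|[s_i,c]\|_{2,\tau}^2\le2\|[y,c]\|_{2,\tau}^2$.

Also $\|y\|_{4,\tau}\le2k^{5/2}$, so $\tau(s_i^4)\le64k^{10}$.

**Step 3: all traces at once.** Let $\bar f_\xi$ be the average of the $f_i$ over the block belonging to $\xi$. By (5.1) and (5.3), every $\tau$ satisfies $\bar f_\xi(\tau)\le3\varepsilon$ for some $\xi$.

By compactness, finitely many of these functions, say $p$ of them, have pointwise minimum less than $4\varepsilon$. They map $T(C)$ onto a compact convex subset of $\mathbb R^p$ disjoint from $[4\varepsilon,\infty)^p$. Separation gives a convex combination of them that is less than $4\varepsilon$ everywhere.

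In view of the block lengths, we obtain finitely supported weights $t_i\ge0$ such that, for all $\tau$,
$$\sum t_i=1,\qquad\sum t_if_i(\tau)\le4\varepsilon,\qquad t_i\,\tau(s_i^4)\le1.\tag{5.4}$$
In particular, $\sum t_i\|q_i-1\|_{2,\tau}\le2\sqrt\varepsilon$.

Put $d_i=\sqrt{t_i}\,s_i$, $S_i=\sum_{r\le i}d_r$ and $s=\sum_id_i$. Fix $\tau$ and $c\in F$. By (5.2), $|\tau(sc)|\le\varepsilon$. Expanding $S_i^2-S_{i-1}^2$ and summing gives
$$\Big|\tau(s^2c)-\sum t_i\tau(q_ic)\Big|\le3\varepsilon,$$
which proves the second estimate.

Write $S=S_{i-1}$ and $d=d_i$. Then
$$\|[S+d,c]\|_{2,\tau}^2=\|[S,c]\|_{2,\tau}^2+\|[d,c]\|_{2,\tau}^2+2\operatorname{Re}\tau(d\,[c,[c,S]]).$$
Summing and using (5.2) and (5.4) gives $\|[s,c]\|_{2,\tau}^2\le6\varepsilon$.

Finally, Cauchy–Schwarz gives $\tau(SdSd)\le\tau(S^2d^2)$ and $2|\tau(Sd^3)|\le\tau(S^2d^2)+\tau(d^4)$. Hence
$$\tau((S+d)^4)-\tau(S^4)\le4\tau(S^3d)+8\tau(S^2d^2)+3\tau(d^4).$$
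Let $\mu=\max_i\tau(S_i^4)^{1/2}$. By (5.2), $\tau(S^3d)\le\delta_i$ and $\tau(S^2d^2)\le\delta_i+t_i\mu\|q_i\|_{2,\tau}$. By (5.4), $\sum t_i\|q_i\|_{2,\tau}\le2$ and $\sum\tau(d_i^4)\le1$. Therefore
$$\mu^2\le12\varepsilon+16\mu+3,$$
and so $\mu\le17$. ∎

**Proof of Theorem C.** By linearity, Proposition 5 applies to any finite set, with the first three errors arbitrarily small and the same fourth-moment bound.

Fix a finite set $F$ of contractions, $M\in\mathbb N$ and $R>0$. Take $L$ so large that $\lambda=\sqrt{R/L}\le1/M$, and let $\delta>0$. Choose self-adjoint $s_1,\dots,s_L$ successively, putting $u_j=e^{i\lambda s_j}$, so that for all traces
$$|\tau(s_jz)|,\ |\tau((s_j^2-1)z)|,\ \|[s_j,z]\|_{2,\tau}\le\delta,\qquad\tau(s_j^4)\le17^2.$$
Here $z$ ranges over $F$, the earlier $u_r$, and the elements $cu_1^m\cdots u_{j-1}^m$ with $c\in F$ and $1\le m\le M$.

Put $a_j=\tau(cu_1^m\cdots u_j^m)$. Since $\tau(|s_j|^3)\le17^{3/2}<72$, Taylor's formula gives
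$$|a_j-(1-m^2\lambda^2/2)a_{j-1}|\le2\delta+12M^3\lambda^3.$$
Consequently,
$$|a_L|\le e^{-R/2}+2L\delta+12M^3R^{3/2}L^{-1/2}.$$

Let $v=u_1\cdots u_L$. We have $\|[u_j,z]\|_{2,\tau}\le\lambda\|[s_j,z]\|_{2,\tau}$. Thus $\|[v,c]\|_{2,\tau}$ and $\|v^m-u_1^m\cdots u_L^m\|_{2,\tau}$ are at most $\delta$ times a constant depending only on $L$ and $M$.

Choose $R$ large, then $L$ large, then $\delta$ small. This makes $\|[v,c]\|_{2,\tau}$ and $|\tau(cv^m)|$ arbitrarily small, uniformly in $\tau$, $c\in F$ and $1\le m\le M$.

By separability, there is a unitary $v\in C^\omega\cap C'$ with $\tau(cv^m)=0$ for all $m\ne0$, $c\in C$ and $\tau\in T_\omega(C)$. Hence
$$\tau(c\,g(v))=\tau(c)\int_{\mathbb T}g\qquad(g\in C(\mathbb T)).$$
Approximate the indicator of a half-circle in $L^2(\mathbb T)$ by continuous functions $0\le g_n\le1$. The unit ball of $C^\omega$ is complete in the uniform $2$-norm [3, Lemma 1.6]. So $g_n(v)$ converges to a projection $p\in C^\omega\cap C'$ with $\tau(cp)=\tau(c)/2$. Now apply (F3). ∎

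## 6. From traces to 𝒵-stability

In this section $P,Q\in\mathcal S$ both have traces, and $C=P\otimes Q$. We only need comparison in $C$ for elements coming from one factor.

**Lemma 6.** *Let $a,b\in P_+$.*

1. *If $Q$ satisfies (BD) with constant $K$, and $Kd_\tau(a)<d_\tau(b)$ on $T(P)$, then $[a]\otimes[1]\le[b]\otimes[1]$.*
2. *If $P$ satisfies (BD), $Q$ satisfies (TD), and $d_\tau(a)<d_\tau(b)$ on $T(P)$, then $[a]\otimes[1]\le2[b]\otimes[1]$.*

*Proof.* It suffices to prove the conclusions for $a'=(a-\varepsilon)_+$, where $\varepsilon>0$.

(1) By (F2), choose $k$ with $kK[a']\le k[b]$. By (BD), there is a Cuntz class $x=[\varphi(e_{11})]$ over $Q$ with $kx\le[1]\le Kkx$. Then
$$[a']\otimes[1]\le Kk[a']\otimes x\le k[b]\otimes x\le[b]\otimes[1].$$

(2) Choose $k$ with $k[a']\le k[b]$, and $R$ with $[1_P]\le R[b]$. By (TD), there is a nonzero $z\in Q_+$ with $R[z]\le[1_Q]$. Thus $[1]\otimes[z]\le[b]\otimes[1]$.

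Let $K$ be a (BD) constant for $P$. Since $\inf_\tau d_\tau(z)>0$, condition (TD) gives an order zero map $\varphi:M_k\to Q$ with
$$Kd_\tau(1-\varphi(1))<d_\tau(z)\qquad(\tau\in T(Q)).$$
To pass from traces to dimension functions here, apply $g(t)=\min(2t,1)$ to the map supplied by (TD), and use $d_\tau(1-g(h))\le2\tau(1-h)$.

Part (1), with the factors exchanged, gives
$$[1]\otimes[1-\varphi(1)]\le[1]\otimes[z]\le[b]\otimes[1].$$
Therefore
$$[a']\otimes[1]\le k[a']\otimes[\varphi(e_{11})]+[1]\otimes[1-\varphi(1)]\le2[b]\otimes[1].\qquad∎$$

**Proposition 7.** *Suppose that $P$ has uniform property Γ. Suppose also that either $Q$ satisfies (BD), or $P$ satisfies (BD) and $Q$ satisfies (TD). Then $C$ is $\mathcal Z$-stable.*

*Proof.* By Lemma 6, there is $K$ such that, for $a,b\in P_+$,
$$Kd_\tau(a)<d_\tau(b)\text{ on }T(P)\quad\Longrightarrow\quad[a]\otimes[1]\le2[b]\otimes[1].\tag{6.1}$$

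Regard $P_\omega$ as a subalgebra of $C_\omega$, so that $P_\omega\cap P'\subset C_\omega\cap C'$. By (F3), choose an order zero map $\psi_0:M_2\to P_\omega\cap P'$ lifting a unital embedding into $P^\omega\cap P'$. With $g(t)=\min(2t,1)$, put
$$\psi=g(\psi_0),\qquad e=1-\psi(1),\qquad f=\psi(e_{11}),\qquad f'=(2\psi_0(e_{11})-1)_+.$$
Then $ff'=f'$. For $\tau\in T_\omega(P)$ and $a\in P$, we have $\tau(e)=0$ and $\tau(af')=\tau(a)/2$.

**Step 1: $e\precsim yf'$ in $C_\omega$ for every nonzero $y\in C_+$.**

By (F5) and centrality of $f'$, there are nonzero positive contractions $y_1\in P$ and $y_2\in Q$ with $y_1f'\otimes y_2\precsim yf'$. Choose $R$ with $[1_Q]\le R[y_2]$.

By (F3) and reindexing, there is an order zero map $\theta:M_{2R}\to P_\omega$ commuting with $y_1$ and $f'$, such that $\tau(\theta(1))=1$ for all limit traces. Put $b=y_1f'\theta(e_{11})$. The map $x\mapsto y_1f'\theta(x)$ has order zero. Hence $2R[b]\le[y_1f']$, and for some $\gamma>0$,
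$$\tau(b)=\frac{\tau(y_1)}{4R}\ge3\gamma\qquad(\tau\in T_\omega(P)).$$
In the Cuntz semigroup of $C_\omega$,
$$2[b\otimes1]\le2R[b\otimes y_2]\le[y_1f'\otimes y_2]\le[yf'].$$
It remains to show that $e\precsim b\oplus b$ over $C_\omega$.

Represent $e$ and $b$ by positive contractions $e_n,b_n\in P$, and fix $\varepsilon>0$. For $\omega$-almost all $n$ and all $\tau\in T(P)$,
$$Kd_\tau((e_n-\varepsilon)_+)\le K\tau(e_n)/\varepsilon<\gamma\le d_\tau((b_n-\gamma)_+).$$
Write $\tilde b_n=b_n\oplus b_n$. By (6.1), there are columns $r_n\in M_{2,1}(C)$ with
$$\|r_n^*(\tilde b_n-\gamma)_+r_n-e_n\|<2\varepsilon.$$
The columns $x_n=(\tilde b_n-\gamma)_+^{1/2}r_n$ are uniformly bounded. They satisfy $g_\gamma(\tilde b_n)x_n=x_n$, where $g_\gamma(t)=\min(t/\gamma,1)$. So they define a column $x$ over $C_\omega$ with $\|x^*g_\gamma(b\oplus b)x-e\|\le2\varepsilon$. Since $\varepsilon$ is arbitrary, Step 1 follows.

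**Step 2: there is $t\in C_\omega\cap C'$ with $t^*t=e$ and $ft=t$.**

This is the excision argument of Matui and Sato [12]; see also [10]. Fix a pure state $\rho$ of $C$, a finite set $U\subset C$ of unitaries containing $1$, and $\varepsilon>0$. There are finitely many $c_i,d_i\in C$ with
$$\Big\|\sum_{i,j}\rho(d_i^*ud_j)c_i^*c_j-u\Big\|<\varepsilon\qquad(u\in U).\tag{6.2}$$
Indeed, nuclearity gives a completely positive approximation $\beta\circ\alpha$ of the identity through a matrix algebra, with $\alpha$ unital. Factoring the Choi matrix of $\beta$ and replacing $\alpha$ by a direct sum of copies, we may assume that $\beta(e_{ij})=c_i^*c_j$. The algebra $\pi_\rho(C)$ contains no nonzero compact operators. So the matrix form of Glimm's lemma approximates $\alpha$ by compressions of $\pi_\rho$, and hence by maps $a\mapsto(\rho(d_i^*ad_j))_{i,j}$.

By excision [1], there is a positive $z\in C$ of norm one for which all the elements
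$$z\big(d_i^*ud_j-\rho(d_i^*ud_j)\big)z$$
are as small as we wish. After a small perturbation of $z$, there is a nonzero $y\in C_+$ with $zy=y$. Step 1 gives $x\in(yf')^{1/2}C_\omega$ with $x^*x$ arbitrarily close to $e$. We may assume $\|x\|\le2$, and we have $zx=fx=x$.

Put $t=\sum_id_ixc_i$. Then $ft=t$. Since $e$ commutes with $C$, sufficiently accurate choices of $z$ and $x$, together with (6.2), give
$$\|t^*ut-ue\|<2\varepsilon\qquad(u\in U).$$
In particular, $\|t^*t-e\|<2\varepsilon$. Expanding $(ut-tu)^*(ut-tu)$ gives $\|ut-tu\|^2\le8\varepsilon$. Since $C$ is separable, a diagonal argument in $C_\omega$ proves Step 2.

Now $e\sim tt^*\precsim(f-\frac12)_+$ in $C_\omega\cap C'$, and (F4) applies. ∎

## 7. The main theorems and their scope

By (F1), we may assume in both proofs that all tensor factors have traces.

**Proof of Theorem A.** Suppose that $A,B\in\mathcal S$ and $A\cong A\otimes B$. Then $B^{\otimes N}$ embeds unitally in $A$ for every $N$. By Lemma 1, $A$ satisfies (BD) and (TD). By Theorem C, $A\otimes B$ has uniform property Γ, and therefore so does $A$.

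If $B$ satisfies (TD), Proposition 7 with $P=A$ and $Q=B$ shows that $A\cong A\otimes B$ is $\mathcal Z$-stable. This proves (2).

For (1), the algebra $D$ cannot be a matrix algebra, so $D\in\mathcal S$. The first paragraph, with $A=B=D$, shows that $D$ satisfies (TD). Now apply (2). ∎

**Proof of Theorem B.** Part (1) is Proposition 7 with $P=A_2$ and $Q=A_1$. For (2), Theorem C shows that $A_2\otimes A_3$ has uniform property Γ, so (1) applies. ∎

**Self-absorption does not give central copies.** Let $D\in\mathcal S$ be the monotracial, $\mathcal Z$-stable UCT algebra with $K_0=\mathbb Q$ and $K_1=\mathbb Q/\mathbb Z$. The Künneth formula and the classification theorem give $D\cong D\otimes D$. This algebra contains the universal UHF algebra unitally, but does not absorb it, because $K_1(D)$ has torsion. Hence $D$ does not embed unitally in $D_\omega\cap D'$. In particular, it is neither strongly self-absorbing nor an infinite tensor power.

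**Simplicity cannot be weakened to the absence of characters.** Let $H=\bigotimes_{\mathbb N}(\mathbb C^2,\zeta)$ for a unit vector $\zeta$. Identify $H$ with $H\otimes H$ by separating even and odd positions. Put
$$E_0=M_{2^\infty}+\mathcal K(H),\qquad E_{n+1}=E_n\otimes E_n\subset\mathcal B(H).$$
These algebras increase, and $D=\overline{\bigcup_nE_n}$ is a separable unital AF algebra with $D\cong D\otimes D$. It contains $M_{2^\infty}$ unitally, so it has no characters. It has $\mathcal K(H)$ as an ideal, so it is not $\mathcal Z$-stable. Thus Theorems A and B both fail without simplicity.

**Some divisibility is needed in Theorem B.** Robert and Rørdam [16, Theorem 7.17] constructed algebras in $\mathcal S$ whose infinite tensor product contains no unital copy of $\mathcal Z$. Grouping the factors gives a threefold product that is not $\mathcal Z$-stable.

We leave open whether (TD) can be omitted from Theorem A(2), and whether the third factor is needed in Theorem B(2).
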